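\documentclass{amsart}
\usepackage{amssymb,esint,enumerate}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Rn}{\mathbb R^{n}}
\newcommand{\B}{\mathcal B}
\newcommand{\X}{\mathcal X}
\newcommand{\La}{\mathcal L}
\newcommand{\Hp}{\mathcal H^{p}_{FIO}}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\w}{\omega}
\newcommand{\ph}{\varphi}
\newcommand{\veps}{\varepsilon}
\newcommand{\lb}{\langle}
\newcommand{\rb}{\rangle}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\wt}{\widetilde}
\newcommand{\osc}{\operatorname{osc}}

\begin{document}

\title[Quasilinear waves and Hardy spaces]{Quasilinear wave equations and Hardy spaces for Fourier integral operators}
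\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 35L72. Secondary 42B35, 35S30, 83C05}

\begin{abstract}
We find the regularity threshold for general quasilinear wave equations, in dimensions $n=2,3$, in the Besov spaces over the Hardy spaces $\Hp(\Rn)$, $2<p\leq\infty$. Regularity of order $s$ is propagated if $s>\frac{n+3}{4}+\frac{n+1}{2p}$, and norm inflation occurs below this exponent. In three dimensions this yields local well-posedness, and vacuum Einstein developments, for large data without symmetry that have only $\frac32+\veps$ derivatives. That is half a derivative below the sharp Sobolev exponent of Smith and Tataru. The metrics involved are merely $C^{1,\veps}$, and the main tool is a square-root cancellation estimate along their null hypersurfaces.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}

The solution operators of a smooth wave equation lose $(n-1)|\frac12-\frac1p|$ derivatives on $L^p(\Rn)$ \cite{Miyachi,Peral,SSS}. They lose none on the Hardy spaces $\Hp(\Rn)$ for Fourier integral operators, introduced by Smith \cite{Smith} for $p=1$ and by Hassell, Portal and Rozendaal \cite{HPR} for all $p$. One motive in \cite{HPR} was the prospect of applying these spaces to hyperbolic equations that are rough or nonlinear. This article treats the case in which the two difficulties occur together, namely the system
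\begin{equation}\label{eq:main}
g^{ij}(u)\partial_i\partial_ju=q^{ij}(u)(\partial_iu,\partial_ju)\quad\text{on }[0,T]\times\Rn,\qquad n\in\{2,3\}.
\end{equation}
Here $u$ takes values in a finite-dimensional real vector space, $g^{ij}=g^{ji}$ is scalar, and $q^{ij}(u)$ is bilinear. The coefficients are smooth and bounded with all their derivatives. We assume that $g^{00}=-1$ and that $(g^{ij}+g^{0i}g^{0j})_{i,j=1}^n$ is uniformly positive definite.

The Sobolev theory of \eqref{eq:main} is well understood. Smith and Tataru \cite{ST} proved local well-posedness in $H^s\times H^{s-1}$ for $s>\frac74$ if $n=2$, and for $s>2$ if $n=3$. Although scaling only requires $s\geq\frac n2$, these exponents are sharp \cite{Lindblad,Ohlmann}. The counterexamples concentrate along a light ray, and $\Hp$ penalizes such concentration when $p>2$. One may therefore ask how far the exponent drops for $p>2$.

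We answer this question in the Besov spaces $\B^{s,p}$ built on $\Hp$. Functions in $\B^{s,p}$ need not belong to $H^r_{\mathrm{loc}}$ for any $r>s$. For each $p\in(2,\infty]$ the threshold turns out to be
\[
s_*(p):=\frac{n+3}{4}+\frac{n+1}{2p},
\]
the exponent above which $\B^{s,p}$ consists of Lipschitz functions. It lies below the exponent of \cite{ST} for $p>n+1$. For $n=3$ and $p=\infty$ it equals $\frac32$, the scaling-critical number of $L^2$ derivatives.

Near the threshold the metric $g(u)$ is only $C^{1,\veps}$, whereas the linear theory on $\Hp$ for general coefficients requires $C^{1,1}$ regularity \cite{HR,LRS}. Moreover, $\partial u$ is too rough for the known multiplier theorems on these spaces. We overcome both problems by using that the coefficients are themselves waves.

\subsection{Square-root cancellation along null hypersurfaces}

Write $d=\frac{n-1}2$. The $\B^{s,\infty}$ norm measures the largest wave packet coefficient of a function. To estimate one such coefficient, at frequency $\la$, we test the equation against a bump function of width $\la^{-1/2}$ and thickness $\la^{-1}$ that travels along a null hypersurface $\Sigma$. The errors are integrals, over a thin tube, of the solution times $\partial u$ or times the second fundamental form of $\Sigma$.

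About $S^{2d}$ directions contribute to the trace of the solution on $\Sigma$ at tangential frequency $S\sqrt\la$. With square-root cancellation, this trace is $S^d$ times the size of a packet. The other factor has size $S^{-d}$, up to a small negative power of $\la$, so essentially nothing may be lost. At a fixed time, however, orthogonality only gives $S^{d+1/2}$.

Our key estimate recovers the missing $S^{1/2}$ by averaging over time intervals of length $1/S$. Its proof meets the same products again, but needs the improved bound for them only at larger values of $S$. Hence a downward induction on $S$ closes the argument. No parametrix and no Strichartz estimate is used.

\subsection{Main results}

We prove the following, for $n\in\{2,3\}$.
\begin{itemize}
\item Theorem \ref{thm:main}: if $2\leq p\leq\infty$ and $s>s_*(p)$, then all data in $\B^{s,p}\times\B^{s-1,p}$ give rise to a solution of \eqref{eq:main} that remains in this space, for a time that depends only on the norm of the data. If also $s>\frac32$, the solution is unique and depends in a Lipschitz manner on the data in a weaker norm. The last condition is automatic for $n=3$, and for $n=2$ and $p\leq6$.
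\item Theorem \ref{thm:sharp}: if $2<p\leq\infty$ and $1\leq s<s_*(p)$, then there is norm inflation in $\B^{s,p}\times\B^{s-1,p}$ for a system of the form \eqref{eq:main}.
\end{itemize}
It follows that the fixed-time estimates of Miyachi and Peral, in their Besov form, hold for \eqref{eq:main} above this threshold (Corollary \ref{cor:classical}). For example, planar data in $C^{3/2+\veps}\times C^{1/2+\veps}$ have $C^{1,\veps}$ solutions. We also construct vacuum spacetimes from data with $\frac32+\veps$ derivatives (Corollary \ref{cor:Einstein}).

We do not prove uniqueness for $n=2$ and $s\leq\frac32$, or continuity of the flow in the strong norm. The endpoint $s=s_*(p)$ and dimensions $n\geq4$ are also left open. For $p=2$, Theorem \ref{thm:main} only gives the classical range $s>\frac n2+1$ of \cite{HKM}, so it complements \cite{ST} and does not contain it.

\subsection{Previous literature}

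The theorem of Smith and Tataru followed work of Bahouri and Chemin \cite{BC}, Tataru \cite{Tataru}, and Klainerman and Rodnianski \cite{KR}. Lower exponents are known under extra structure, such as radial symmetry \cite{Wang} or the null structure of the minimal surface equation \cite{AIT}. For the Einstein equations, Klainerman, Rodnianski and Szeftel \cite{KRS} reached curvature in $L^2$, a level at which the equations in wave coordinates are already ill posed \cite{EL}. For semilinear equations, Gr\"unrock \cite{Grunrock} approached the scaling exponent by using Fourier--Lebesgue spaces.

Linear equations with rough coefficients were studied on $\Hp$ in \cite{HR,LRS}. Frey and Portal \cite{FP} treated Lipschitz coefficients of a special form on adapted spaces. The Besov variants of $\Hp$ are due to Rozendaal and Schippa \cite{RS}. The nonlinear applications in \cite{RS,LRSY} concern semilinear equations without derivatives in the nonlinearity.

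Several of our tools are borrowed. The gain of regularity from the Raychaudhuri equation is due to Klainerman and Rodnianski \cite{KR}. Its formulation for graphs, wave packets adapted to rough null hypersurfaces, and the role of $\frac{n-1}{2}$ tangential derivatives of $\partial u$ on such hypersurfaces come from \cite{ST}. There the tangential regularity is deduced from the $H^s$ energy, which is infinite in our setting; Proposition \ref{prop:flux} takes its place. Testing a solution against wave packets is also the method of \cite{IT}, and the paralinearization follows Bony \cite{Bony} and Meyer \cite{Meyer}.

\subsection{Organization of this paper}

Section \ref{sec:prelim} contains the function spaces, a fixed-time restriction estimate and the paralinearization. In Section \ref{sec:null} we construct the null hypersurfaces. Section \ref{sec:flux} is the core of the article, and contains the cancellation estimate and the resulting linear bound. Well-posedness is proved in Section \ref{sec:wp} and sharpness in Section \ref{sec:sharp}. The appendix supplies the energy estimate behind uniqueness.

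\subsection{Notation}

Throughout, $d=\frac{n-1}{2}\in\{\frac12,1\}$ and $r_p=d(\frac12-\frac1p)$. We write $x^0=t$, $\partial=(\partial_t,\nabla)$ and $v[t]=(v(t),\partial_tv(t))$. Repeated indices are summed, with $0\leq i,j\leq n$ and $1\leq k,l\leq n-1$. A $C^1$ function solves \eqref{eq:main} if it does so in distributions after the left-hand side is put in divergence form. A \emph{smooth solution} is one in $C^\infty([0,T];H^\infty)$.

Fix a radial $\psi\in C^\infty_c$ that equals $1$ on the unit ball and vanishes outside the ball of radius $2$. Set $f_{\leq\mu}=\psi(D/\mu)f$ for $\mu>0$. The letters $\la,\ka\geq1$ denote powers of $2$, and $f_\la=P_\la f=f_{\leq\la}-f_{\leq\la/2}$, except that $f_1=f_{\leq1}$. On $\R^{n-1}$ we write $\Pi_{\leq\mu}=\psi(D/\mu)$, $\Pi_\mu=\Pi_{\leq\mu}-\Pi_{\leq\mu/2}$ and $\Pi_{>\mu}=1-\Pi_{\leq\mu}$. The spectrum of a function is the support of its Fourier transform. We write $A\ll B$ if $CA\leq B$ for a sufficiently large constant $C$, and $N$ is an arbitrarily large exponent. The words bounded and Lipschitz always refer to uniform bounds.

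\section{Function spaces and paradifferential calculus}\label{sec:prelim}

This section collects the facts that do not involve null hypersurfaces.

\subsection{Besov spaces for Fourier integral operators}

For $\la\geq2$, let $\Theta_\la\subseteq S^{n-1}$ be a maximal $\la^{-1/2}$-separated set, so that $\#\Theta_\la\eqsim\la^d$. Let $(\chi_\la^\w)_{\w\in\Theta_\la}$ be the usual associated partition of unity, homogeneous of degree zero \cite[Section IX.4]{Stein}. Set $P_\la^\w=\chi^\w_\la(D)P_\la$. For $\la=1$ there is one piece, $P_1$. The kernels of these operators are bounded in $L^1$, as are those of slightly larger multipliers $\wt P_\la^\w$ with $\wt P_\la^\w P_\la^\w=P_\la^\w$.

\begin{definition}
For $p\in[2,\infty]$ and $s\in\R$, the space $\B^{s,p}$ is defined by the norm
\[
\|f\|_{\B^{s,p}}:=\Big(\sum_\la\sum_{\w\in\Theta_\la}\la^{(s+r_p)p}\|P_\la^\w f\|_{L^p}^p\Big)^{1/p},
\]
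with a supremum if $p=\infty$. We set $\X^{s,p}:=\B^{s,p}\times\B^{s-1,p}$.
\end{definition}

By \cite[Proposition 4.1]{Rozendaal}, this norm is equivalent to the $\ell^p$ norm of the sequence $\la^s\|f_\la\|_{\Hp}$. In particular, $\B^{s,p}$ lies between $\lb D\rb^{-s-\delta}\Hp$ and $\lb D\rb^{-s+\delta}\Hp$ for each $\delta>0$. One has $\B^{s,2}=H^s$, and
\begin{equation}\label{eq:embed}
B^{s+r_p}_{p,p}\subseteq\B^{s,p}\subseteq B^{s-r_p}_{p,p}.
\end{equation}
These embeddings are immediate for $p\in\{2,\infty\}$, and follow by interpolation in between.

For $0\neq\theta\in C_c^\infty$, the function $\theta(x)\sum_{\la,\w}\la^{-s-d/2}(\log2\la)^{-1}e^{i\la\w\cdot x}$ belongs to every $\B^{s,p}$, and to no $H^r$ with $r>s$.

\begin{lemma}\label{lem:split}
For $p\in[2,\infty]$ and $\veps\in\R$,
\[
\B^{s_*(p)+\veps,p}\subseteq\B^{s_*(2)+\veps,2}+\B^{s_*(\infty)+\veps,\infty}\subseteq B^{1+\veps}_{\infty,\infty}.
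\]
If $f\in L^2$ has compact spectrum, then both summands can be taken in $H^\infty$.
\end{lemma}

\begin{proof}
Since $s_*(2)=\frac n2+1$ and $s_*(\infty)=1+\frac d2$, the second embedding follows from Sobolev embedding and \eqref{eq:embed}. For the first, let $p<\infty$ and let $f$ have norm one. With $\tau_\la=\la^{-1-d-\veps}$, this means that $\sum\la\tau_\la^{-p}\|P_\la^\w f\|_p^p=1$. Cut each $P_\la^\w f$ at height $\tau_\la$, apply $\wt P_\la^\w$ to both parts, and sum. The small parts give an element of $\B^{s_*(\infty)+\veps,\infty}$. A large part has squared $L^2$ norm at most $\tau_\la^{2-p}\|P^\w_\la f\|_p^p$, and $\la^{n+2+2\veps}\tau_\la^2=\la$. So the large parts give an element of $H^{n/2+1+\veps}$.
\end{proof}

\subsection{Restriction to hypersurfaces}

A \emph{$\la$-wave of size $a$} is a sum $f=\sum_{\w\in\Theta_\la}f^\w$, where $\|f^\w\|_\infty\lesssim a$ and $f^\w$ has spectrum in $\{\lb\xi\rb\eqsim\la,\ |\xi/|\xi|-\w|\lesssim\la^{-1/2}\}$. Then $|f|\lesssim\la^da$. Translates of $f$, and $\la^{-1}\nabla f$, are again $\la$-waves of size $a$.

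\begin{lemma}\label{lem:fixed}
Let $\ph\in C^2(\R^{n-1})$ satisfy $|\nabla\ph|\leq1$ and $|\nabla^2\ph|\lesssim1$, and write $\wt f(y,z)=f(y,\ph(y)+z)$. Let $f$ be a $\la$-wave of size $a$, let $B\subseteq\R^{n-1}$ be a ball of radius $\rho=\la^{-1/2}$, and let $S\geq1$.
\begin{enumerate}
\item For each interval $J$ of length $S/\la$ one has $\fint_J\fint_B|\Pi_{\leq S/\rho}\wt f|^2\ud y\ud z\lesssim S^{2d}a^2$.
\item For each $z$ one has $\fint_B|\Pi_{\leq S/\rho}\wt f|^2\ud y\lesssim S^{2d+1}a^2$.
\item If $F$ has spectrum in $\{|\xi|\leq\mu/2\}$, then $|\Pi_{>\mu}\wt F|\lesssim\mu^{-2}\|\nabla F\|_\infty$. In particular, $|\Pi_{>\mu}\wt f|\lesssim(\la/\mu)^2a$ for $\mu\gg\la$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We may assume that $\la\gg1$, that $B$ and $J$ are centered at $0$, and that $\ph(0)=0$. Set
\[
F^\w(Y,Z)=f^\w(\rho Y,\rho\nabla\ph(0)\cdot Y+Z/\la),\qquad\Phi(Y)=\la\big(\ph(\rho Y)-\rho\nabla\ph(0)\cdot Y\big).
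\]
Then $\wt f(\rho Y,Z/\la)=\sum_\w F^\w(Y,Z+\Phi(Y))$, and $|\nabla^j\Phi|\lesssim\lb Y\rb^{2-j}$ for $j\leq2$.

For $S'\geq1$, let $\Theta(S')$ be the set of those $\w$ that make an angle at most $S'\rho$ with the normal line to the graph at $0$. It has $O(S'^{2d})$ elements. For $\w\in\Theta(S')$, a displacement of $\xi$ by $\la/S'$ along the normal has a component of size $O(\sqrt\la)$ orthogonal to $\w$. Hence the spectra of these $F^\w$ have bounded overlap after being thickened by a small multiple of $\{|\eta|\leq1,|\zeta|\leq1/S'\}$. By Plancherel's theorem, any sum of them has $L^2$ norm $\lesssim S'^{d+1/2}a$ on each product of a unit ball and an interval of length $S'$. The shear by $\Phi$ costs a power of $\lb Y\rb$, which is absorbed by the kernel of $\Pi_{\leq S}$. This deals with $\Theta(CS)$, for a large constant $C$.

Now let $S'\geq CS$, and let $F$ be the sum over $\Theta(2S')\setminus\Theta(S')$. On its spectrum $|\eta|\eqsim S'$ and $|\zeta|\lesssim1$. So $F=\Delta_YE$, where $E$, $\partial_ZE$ and $\partial_Z^2E$ obey the above $L^2$ bound with an extra factor $S'^{-2}$. We have
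\[
F(Y,Z+\Phi)=(\nabla_Y-\nabla\Phi\,\partial_Z)^2\big[E(Y,Z+\Phi)\big].
\]
Moving the $Y$-derivatives onto the kernel of $\Pi_{\leq S}$ gives the bound $S^2S'^{d-3/2}a$. Since $d\leq1$, the sum over dyadic $S'$ is $\lesssim S^{d+1/2}a$, as required.

(2) Apply (1) to $f$ and $\la^{-1}\partial_nf$, and use the Sobolev inequality on a $z$-interval of length $1/\la$.

(3) If $\ph$ is replaced by its affine approximation at $y_0$, then $\Pi_{>\mu}\wt F=0$. The replacement changes $\wt F$ by $O(|y-y_0|^2\|\nabla F\|_\infty)$. For the last statement use $\|\nabla f\|_\infty\lesssim\la^{1+d}a\leq\la^2a$.
\end{proof}

\subsection{The paradifferential equation}

For a function $v$ on $[0,T]\times\Rn$, set $V_\la:=(\la v_\la,\partial v_\la)$. We abbreviate $(g(u))_{\leq\mu}$ to $g_{\leq\mu}$, and write $\Omega_\la(x)=\la^n\lb\la x\rb^{-N}$.

\begin{proposition}\label{prop:para}
Let $T\leq1$, and let $u$ be a smooth solution of \eqref{eq:main} with $|\partial u|\leq M$. There is a linear operator $\La$ with $\La u=0$ and the following properties. The implicit constants depend on $u$ only through $M$.
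\begin{enumerate}
\item For data in $H^\infty$, the equation $\La v=0$ has a unique smooth solution, and $\|v[t]\|_{\X^{r,2}}\lesssim_r\|v[0]\|_{\X^{r,2}}$ for all $r>1$.
\item For such $v$, the function $F_\la:=g^{ij}_{\leq\la/8}\partial_i\partial_jv_\la$ satisfies, for $p\in\{2,\infty\}$,
\begin{equation}\label{eq:crude}
\|F_\la\|_p\lesssim\sum_\ka\min(1,\ka/\la)^N\|V_\ka\|_p,\qquad\|\partial_tV_\la\|_p\lesssim\la\|V_\la\|_p+\|F_\la\|_p.
\end{equation}
\item For $\la\gg1$ one has $F_\la=F^1+F^2+F^3$. Here $F^1$ is a finite sum of terms
\[
\int c_{h_1,h_2}(t,x)\,\partial u_{\leq C\la}(t,x+h_1)\,V_\ka(t,x+h_2)\ud m(h_1,h_2),
\]
with $\ka\eqsim\la$, with $c_{h_1,h_2}$ bounded and Lipschitz in $x$, and with $\int\lb\la h_1\rb^N\lb\la h_2\rb^N\ud|m|\lesssim1$. Moreover,
\begin{align*}
|F^2|&\lesssim\sum_{\ka'\eqsim\ka\gg\la}\Omega_\la*\big((\Omega_\ka*|\partial u_{\ka'}|)(\Omega_\ka*|V_\ka|)\big),\\
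\|F^3\|_\infty&\lesssim\la^{-1}\sum_\ka\min(1,\ka/\la)^N\|V_\ka\|_\infty.
\end{align*}
\end{enumerate}
\end{proposition}

\begin{proof}
Write \eqref{eq:main} as $\partial_t^2u=\mathcal N(u)$, where $\mathcal N(u)=G(u)\nabla\partial u-q(u)(\partial u,\partial u)$. Then $\mathcal N(u)$ is the sum of $\mathcal N(u_1)$ and of the differences $\mathcal N(u_{\leq\ka})-\mathcal N(u_{\leq\ka/2})$, which equal
\begin{multline*}
G(u_{\leq\ka})\nabla\partial u_\ka+\big(G(u_{\leq\ka})-G(u_{\leq\ka/2})\big)\nabla\partial u_{\leq\ka/2}
-q(u_{\leq\ka})(\partial u_\ka,\partial u_{\leq\ka})\\
-q(u_{\leq\ka})(\partial u_{\leq\ka/2},\partial u_\ka)
-\big(q(u_{\leq\ka})-q(u_{\leq\ka/2})\big)(\partial u_{\leq\ka/2},\partial u_{\leq\ka/2}).
\end{multline*}
Let $O_\ka(c)$ denote a function whose spatial derivatives of order $j$ are $O(c\ka^j)$. For smooth $F$,
\begin{align*}
F(u_{\leq\ka})&=F(u)_{\leq\ka/8}+O_\ka(\ka^{-1}),\\
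F(u_{\leq\ka})-F(u_{\leq\ka/2})&=\big(F'(u)_{\leq\ka/8}+O_\ka(\ka^{-1})\big)u_\ka,\\
F(u_{\leq\ka})&=F(u)_{\leq\ka/8}+F'(u)_{\leq\ka/8}(u_{\leq\ka}-u_{\leq\ka/8})+O_\ka(\ka^{-2}).
\end{align*}
The first two hold because $u$ is Lipschitz. The remainder in the third vanishes for affine $F$. To estimate it at $x_0$ we may thus assume that $F(u(x))=O(|x-x_0|^2)$ and $F'(u(x))=O(|x-x_0|)$, and then each term obeys the stated bounds at $x_0$.

Substituting these expansions gives $\La u=0$ for an operator
\[
\La v=\sum_\ka\Big(g^{ij}_{\leq\ka/8}\partial_i\partial_jv_\ka+\big(B_\ka+O_\ka(\ka^{-1})\big)(V_\ka,\ka^{-1}\nabla V_\ka)\Big).
\]
Here $B_\ka$ is a finite sum of products $F(u)_{\leq\ka/8}\cdot\beta(D/\ka)\partial u$ with $\beta\in C_c^\infty$.

Apply $P_\la$ to $\La v=0$. The principal part yields $F_\la$, up to the terms
\[
[P_\la,g_{\leq\la/8}]\nabla\partial v_\ka\quad\text{and}\quad P_\la\big((g_{\leq\ka/8}-g_{\leq\la/8})\nabla\partial v_\ka\big),\qquad\ka\eqsim\la.
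\]
These are superpositions, at scale $1/\la$, of products of translates of $\nabla g_{\leq C\la}$ and of $V_\ka$. Note that
\begin{equation}\label{eq:chain}
\partial g_{\leq\mu}=g'(u)\partial u_{\leq\mu}+O(\mu^{-1}),\qquad g(u)-g_{\leq\mu}=g'(u)(u-u_{\leq\mu})+O(\mu^{-2}).
\end{equation}
So these terms are of the form $F^1+F^3$. The terms containing $B_\ka$ vanish if $\ka\ll\la$, and are of the form $F^1$ if $\ka\eqsim\la$. If $\ka\gg\la$, only frequencies $\eqsim\ka$ of $\partial u$ contribute, and we get $F^2$. The terms containing $O_\ka(\ka^{-1})$ go into $F^3$. This proves (3), and bounding $\partial u$ by $M$ in each term proves (2).

Because $u$ is smooth, $\La-g^{ij}(u)\partial_i\partial_j$ maps $\X^{r,2}$ to $H^{r-1}$ for all $r>1$. This gives solvability. For $\la\gg1$, the metric $g_{\leq\la/8}$ is Lipschitz and uniformly hyperbolic, so that $\|V_\la(t)\|_2\lesssim\|V_\la(0)\|_2+\int_0^t\|F_\la\|_2$. For $\la\lesssim1$ this inequality follows from \eqref{eq:crude}. Summing in $\la$ and applying Gronwall's lemma proves (1).
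\end{proof}

\section{Null hypersurfaces}\label{sec:null}

In this section $u$ is a smooth solution of \eqref{eq:main} with $\sup_t\|\partial u(t)\|_{C^\veps}\leq M$, where $0<\veps\leq\frac14$. Constants depend on $u$ only through $M$. We construct null hypersurfaces that are one derivative smoother than the metric.

\subsection{The Raychaudhuri equation}

Write $x=(y,x_n)$. A graph $\Sigma=\{x_n=\ph(t,y)\}$ is null for $g(u)$ if
\begin{equation}\label{eq:eikonal}
\partial_t\ph=H(U,\nabla\ph),\qquad U:=u|_\Sigma,
\end{equation}
where $H=H_\pm(u,\eta)$ is one of the two roots of the characteristic quadratic. These roots are smooth, and $|H_+-H_-|\gtrsim1$. The integral curves $y=\gamma(t)$ of $L:=\partial_t-H_\eta\cdot\nabla_y$ are the \emph{generators} of $\Sigma$. In the next lemma, linear and quadratic forms have coefficients that are smooth functions of $(U,\nabla\ph)$.

\begin{lemma}\label{lem:Ray}
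There are a positive definite matrix $m^{kl}(U,\nabla\ph)$, a linear form $\ell$ in $(\partial u)|_\Sigma$, and a quadratic form $Q$ in $((\partial u)|_\Sigma,\nabla^2\ph)$, such that each smooth solution of \eqref{eq:eikonal} satisfies
\[
L\vartheta=Q,\qquad\text{where }\vartheta:=m^{kl}\partial_k\partial_l\ph-\ell.
\]
\end{lemma}

\begin{proof}
We let $Q$ change from line to line. Differentiating \eqref{eq:eikonal} gives
\begin{equation}\label{eq:Lphi}
L\partial_k\ph=H_u\partial_kU,\qquad L\partial_k\partial_l\ph=H_u\partial_k\partial_lU+Q.
\end{equation}
It also shows that all components of $\partial^2\ph$ are linear forms in $((\partial u)|_\Sigma,\nabla^2\ph)$.

Use the coordinates $(t,y,z)$, where $z=x_n-\ph$, with dual variables $(\tau,\eta,\zeta)$. On $\Sigma$, the covector $\mathrm dz$ is null and its metric dual is a nonzero multiple of $L$. Hence the principal symbol of the equation on $\Sigma$ has the form $m^{kl}\eta_k\eta_l+(\tau-H_\eta\cdot\eta)c(\tau,\eta,\zeta)$, with $c$ linear. Here $m$ is the form that $g$ induces on $(\mathrm dz)^\perp/\R\,\mathrm dz$, so it is positive definite. Restricting \eqref{eq:main} to $\Sigma$ therefore gives $m^{kl}\partial_k\partial_lU=L\ell_0+Q$ for a linear form $\ell_0$ in $(\partial u)|_\Sigma$. Contract the second identity in \eqref{eq:Lphi} with $m^{kl}$, and set $\ell=H_u\ell_0$.
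\end{proof}

\subsection{Admissible hypersurfaces}

For a null graph over $[0,t_0]\times\R^{n-1}$, an interval $I\subseteq[0,t_0]$ and $0<r\leq\rho$, set
\begin{align*}
\|f\|_{I,\rho}&:=\sup_\gamma\Big(\int_I\int_{|y-\gamma(t)|\leq\rho}|f(t,y)|^2\ud y\ud t\Big)^{1/2},\\
\osc_{r,\rho}(f)&:=\sup_{|h|\leq r}\|f(t,y+h)-f(t,y)\|_{[0,t_0],\rho},
\end{align*}
where $\gamma$ runs over the generators. The flow of $L$ will be bi-Lipschitz. Then, for $C\geq1$, a tube of radius $C\rho$ is covered by $O(C^{2d})$ tubes of radius $\rho$. It follows that convolution with a rapidly decaying kernel at a scale $\lesssim\rho$ is bounded in $\|\cdot\|_{I,\rho}$. It also follows that multiplying $r$ and $\rho$ by constants changes $\osc_{r,\rho}$ by a bounded factor, and that $\|\Pi_{>1/r}f\|_{[0,t_0],\rho}\lesssim\osc_{r,\rho}(f)$.

\begin{proposition}\label{prop:null}
Let $T$ be small in terms of $M$ and $\veps$. For each $t_0\in(0,T]$ and each sign, \eqref{eq:eikonal} has a smooth solution on $[0,t_0]\times\R^{n-1}$ with these properties.
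\begin{enumerate}
\item $|\nabla\ph|\leq1$ and $\sup_t\|\partial^2\ph(t)\|_{C^\veps}\lesssim1$. Also, $\ph$, $\nabla\ph$ and $\nabla^2\ph$ vanish at $(t_0,0)$.
\item For $0<r\leq\rho\leq1$ one has $\osc_{r,\rho}(\partial^2\ph)\lesssim\osc_{r,\rho}((\partial u)|_\Sigma)+\rho^\veps r^d$.
\end{enumerate}
\end{proposition}

We call these hypersurfaces \emph{admissible}, together with those obtained in the same way after a rigid motion of $\Rn$. We cannot simply take $\ph(t_0)=0$. Then $\vartheta(t_0)$ would be a fixed-time trace of $\partial u$, which the right-hand side in (2) does not control.

\begin{proof}
We first choose $\ph(t_0)$ so that $\vartheta(t_0)$ is Lipschitz. Given $\ph_0$ with $\|\ph_0\|_{C^{1,\veps}}\leq\frac12$, evaluate $m$ and $\ell$ at time $t_0$ on the graph of $\ph_0$. Both are bounded in $C^\veps$. For $\Lambda\geq1$, the equation
\[
m^{kl}\partial_k\partial_lw-\Lambda^2w=\ell
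\]
has a unique solution in $C^{2,\veps}(\R^{n-1})$, and $\Lambda^2w(\cdot/\Lambda)$ is bounded in $C^{2,\veps}$ independently of $\Lambda$. This is the global Schauder theorem \cite[Chapter 4]{Krylov}, after rescaling. Let $Jw$ be the second-order Taylor polynomial of $w$ at $0$. Then $w-\psi(\Lambda\cdot)Jw$ has $C^{1,\veps}$ norm $\lesssim\Lambda^{\veps-1}$. Fix $\Lambda$ so that this norm is at most $\frac12$.

The map $\ph_0\mapsto w-\psi(\Lambda\cdot)Jw$ now preserves a compact convex subset of $C^1_{\mathrm{loc}}$. It is continuous, by the uniform $C^{2,\veps}$ bound and the uniqueness of $w$. By the Schauder--Tychonoff theorem it has a fixed point, which we take as $\ph(t_0)$. This function is smooth by elliptic regularity, is bounded in $C^{2,\veps}$, and has vanishing $2$-jet at $0$. Moreover, $\vartheta(t_0)=\Lambda^2w-m^{kl}\partial_k\partial_l(\psi(\Lambda\cdot)Jw)$ is bounded and Lipschitz.

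Solve \eqref{eq:eikonal} backwards by characteristics. The solution persists while $\nabla\ph$ and $\nabla^2\ph$ remain bounded. Suppose that $|\nabla\ph|\leq1$ and $\|\nabla^2\ph\|_{C^\veps}\leq C_1$ on $[t_1,t_0]$. If $T$ is small in terms of $C_1$, then the flow of $L$ is bi-Lipschitz with constant $2$. Integrating \eqref{eq:Lphi} and $L\vartheta=Q$ along it gives $|\nabla\ph|\leq\frac34$ and $\|\nabla\ph\|_{C^\veps}+\|\vartheta\|_{C^\veps}\lesssim1$, with a constant independent of $C_1$. The interior Schauder estimate for $m^{kl}\partial_k\partial_l\ph=\vartheta+\ell$ then bounds $\|\nabla^2\ph\|_{C^\veps}$ independently of $C_1$. A continuity argument proves (1).

For (2), write $\osc=\osc_{r,\rho}$. By the triangle inequality, $\osc(f)$ is comparable to the supremum over $\gamma$ of the $L^2_t$ norm of
\[
\Big(\int_{|y-\gamma(t)|\leq\rho}\fint_{|y'-y|\leq r}|f(t,y)-f(t,y')|^2\ud y'\ud y\Big)^{1/2}.
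\]
Composition with the flow of $L$ only changes $r$, $\rho$ and the measure in this expression by bounded factors. So integrating $L\vartheta=Q$ from $t_0$ gives
\[
\osc(\vartheta)\lesssim\rho^dr+T\osc(Q)\lesssim\rho^dr+\osc((\partial u)|_\Sigma)+T\osc(\nabla^2\ph).
\]
For $|h|\leq r$ let $\delta_hf=f(\cdot+h)-f$. Then $m^{kl}\partial_k\partial_l\delta_h\ph=\delta_h(\vartheta+\ell)+O(r)$. By (1), $\nabla\delta_h\ph$ varies by $O(r\rho^\veps)$ on a ball $2B$ of radius $2\rho$. After subtracting an affine function from $\delta_h\ph$, the interior $H^2$ estimate yields
\[
\|\delta_h\nabla^2\ph\|_{L^2(B)}\lesssim\|\delta_h(\vartheta+\ell)\|_{L^2(2B)}+\rho^{d+\veps-1}r.
\]
The last term is at most $\rho^\veps r^d$, since $d\leq1$. Center $B$ at $\gamma(t)$, take the $L^2_t$ norm, and absorb $T\osc(\nabla^2\ph)$. This proves (2) for $\nabla^2\ph$, and hence for $\partial^2\ph$.
\end{proof}

\section{Flux estimates and propagation of wave packets}\label{sec:flux}

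In this section we show that the equation $\La v=0$ propagates $\X^{r,\infty}$ regularity.

\subsection{The main estimates}

Fix $\veps\in(0,\frac14]$ and $M\geq1$. Let $u$ be a smooth solution of \eqref{eq:main}, and let $\La$ be as in Proposition \ref{prop:para}. We assume throughout that $u=u'+u''$, where $u'$ and $u''$ are smooth solutions of $\La v=0$ and
\begin{equation}\label{eq:hyp}
\|u'[t]\|_{\X^{s_*(2)+\veps,2}}+\|u''[t]\|_{\X^{s_*(\infty)+\veps,\infty}}\leq M\qquad(0\leq t\leq T).
\end{equation}
By Lemma \ref{lem:split}, the results of Section \ref{sec:null} apply. Constants may depend on $\veps$, $M$ and the exponent $r$ below, but not otherwise on $u$ or $v$.

\begin{theorem}\label{thm:linear}
For each $r>s_*(\infty)$ there is a $T_0=T_0(r,\veps,M)>0$ such that, if $T\leq T_0$, then every smooth solution of $\La v=0$ satisfies
\[
\sup_{0\leq t\leq T}\|v[t]\|_{\X^{r,\infty}}\lesssim\|v[0]\|_{\X^{r,\infty}}.
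\]
\end{theorem}

Set $\sigma:=r-1+\frac d2>d$ and $a:=\sup_t\|v[t]\|_{\X^{r,\infty}}$. Then $V_\ka(t)$ is a $\ka$-wave of size $\ka^{-\sigma}a$. For an admissible hypersurface $\Sigma$ and $h\in\Rn$, write $f|_h(t,y):=f(t,(y,\ph(t,y))+h)$. For $R\geq1$, set
\[
K_R(v):=\sup\ \ka^{\sigma+d/2}S^{1/2-d}\,\big\|\Pi_{S\sqrt\ka}(V_\ka|_h)\big\|_{I,\ka^{-1/2}}.
\]
The supremum is over all $\ka$, all $S\geq R$, all $|h|\leq S/\ka$ and all intervals with $|I|\leq1/S$. For $K_R(u'')$ we always take $\sigma=d+\veps$. Lemma \ref{lem:fixed} (2) bounds the expression under the supremum by a multiple of $S^{1/2}a$. The following square-root cancellation estimate removes this loss.

\begin{proposition}\label{prop:flux}
One has $K_1(u'')\lesssim1$ and $K_1(v)\lesssim a$, uniformly in $\Sigma$.
\end{proposition}

\subsection{Proof of Proposition \ref{prop:flux}}

\subsubsection{Preliminary work}

Fix $R\geq1$ and an interval $I$ with $|I|\leq1/R$, and set
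\[
a_R:=a+K_{2R}(v),\qquad M_R:=1+K_{2R}(u'').
\]
Covering $I$ by intervals of length $1/S$ gives
\begin{equation}\label{eq:level}
R^{1/2}\big\|\Pi_{S\sqrt\ka}(V_\ka|_h)\big\|_{I,\ka^{-1/2}}\lesssim\ka^{-\sigma-d/2}S^da_R\qquad\text{if }S\geq\max(2R,\ka|h|).
\end{equation}
By Lemma \ref{lem:fixed} (2), the same bound with an extra factor $S^{1/2}$ holds for all $S\geq1$, and even for $\Pi_{\leq S\sqrt\ka}$. By Lemma \ref{lem:fixed} (3), the levels $S\gg\sqrt\ka$ contribute $O(\ka^{-\sigma}a)$ pointwise. Summing over $S$, and over $O(R)$ intervals, we obtain
\begin{equation}\label{eq:trace}
\big\|V_\ka|_h\big\|_{[0,t_0],\ka^{-1/2}}\lesssim(R+\ka|h|)^{1/2}\ka^{-\sigma}a_R.
\end{equation}
On thick slabs there is no loss. If $D'\geq R/\ka$ and $\rho'\geq\ka^{-1/2}$, then
\begin{equation}\label{eq:slab}
R\fint_{|z|\leq D'}\big\|V_\ka|_{ze_n}\big\|_{I,\rho'}^2\ud z\lesssim\rho'^{2d}\ka^{d-2\sigma}a_R^2.
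\end{equation}
Indeed, Lemma \ref{lem:fixed} (1) handles the levels up to $\min(2\ka D',C\sqrt\ka)$, and \eqref{eq:level} handles the remaining levels $S\lesssim\sqrt\ka$.

By \eqref{eq:hyp} and the Sobolev inequality in $x_n$, for all $t$ and $h$,
\begin{equation}\label{eq:uprime}
\big\|(\ka u'_\ka,\partial u'_\ka)|_h(t)\big\|_{L^2(\R^{n-1})}\lesssim\ka^{-d-\veps}.
\end{equation}
Hence \eqref{eq:trace} and \eqref{eq:slab} also hold for $(\ka u_\ka,\partial u_\ka)$, with $\sigma=d+\veps$ and with $M_R$ in place of $a_R$.

Now fix $\la\gg1$ with $R\lesssim\sqrt\la$, and set
\[
\rho:=\la^{-1/2},\qquad\nu:=R/\rho,\qquad D:=R/\la.
\]
Note that $D\lesssim\rho\lesssim1/R$. Also fix $h$ with $|h|\leq D$, and a generator $\gamma$. We evaluate functions on spacetime at the point $(t,(y,\ph(t,y)+z)+h)$, and regard them as functions of $(t,y,z)$ for $t\in I$ and $|z|\leq2D$. Derivatives $\partial_\alpha$ refer to the coordinates $(t,y-\gamma(t),z)$, and $Y:=(y-\gamma(t))/\rho$. In these coordinates
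\[
g^{ij}_{\leq\la/8}\partial_i\partial_j=G^{\alpha\beta}\partial_\alpha\partial_\beta+G^\alpha\partial_\alpha,
\]
with $G^{tt}=-1$, $G^t=0$, $G^k=\gamma_k''=O(1)$ and $G^z=-g^{ij}_{\leq\la/8}\partial_i\partial_j\ph$.

\subsubsection{The coefficients}

For $b=b(t,y,z)$, set
\[
[b]:=\sup_{\nu\ll\mu\lesssim\la}\ \sup_{\gamma_1}\ \mu^d\Big(R\int_I\sup_{|z|\leq2D}\int_{|y-\gamma_1(t)|\leq\rho}|\Pi_{>\mu}b|^2\ud y\ud t\Big)^{1/2},
\]
where $\gamma_1$ runs over the generators. Call $b$ \emph{tame} if $[b]\lesssim R\rho^\veps M_R$.

Functions that are $O(1/\la)$, or Lipschitz in $y$, are tame. If $c$ is bounded and Lipschitz in $y$, then
\[
\Pi_{>\mu}(cb)=\Pi_{>\mu}(c\,\Pi_{>\mu/8}b)+O(\mu^{-1}\|b\|_\infty).
\]
So multiplication by $c$ preserves tame functions of size $O(R)$, after enlarging the constant in $\nu\ll\mu$. We do this only a bounded number of times.

\begin{lemma}\label{lem:tame}
The functions $\lb\la h'\rb^{-1}\partial u_{\leq C\la}(\cdot+h')$, for $h'\in\Rn$, are bounded and tame. So are $\partial^2\ph$, $G^\alpha$ and the first derivatives of $G^{\alpha\beta}$. The function $\la G^{zz}$ is $O(R)$ and tame.
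\end{lemma}

\begin{proof}
We claim that, for $|h_0|\lesssim D$ and $\nu\ll\mu\lesssim\la$,
\begin{equation}\label{eq:slice}
R^{1/2}\big\|\Pi_{>\mu}(\partial u_{\leq C\la}|_{h_0+h'})\big\|_{I,\rho}\lesssim\lb\la h'\rb\mu^{-d}\rho^\veps M_R.
\end{equation}
By Lemma \ref{lem:fixed} (3), the frequencies $\ka\ll\mu$ of $\partial u$ contribute $O(\rho^d/\mu)$, which is acceptable. For $\mu\lesssim\ka\lesssim\la$, only levels $S\geq\mu/\sqrt\ka\gg R$ occur. If \eqref{eq:level} does not apply to such a level, then $S\lesssim\la|h'|$, and the extra factor $S^{1/2}$ is $\lesssim\lb\la h'\rb$. Using also \eqref{eq:uprime}, frequency $\ka$ thus contributes $\lesssim\lb\la h'\rb\ka^{-d-\veps}M_R$. This proves \eqref{eq:slice}, since $\mu\geq1/\rho$.

On $\partial u_{\leq C\la}$, the operator $\la^{-1}\partial_n$ acts as a convolution at scale $1/\la$. So \eqref{eq:slice} persists after applying it. By the fundamental theorem of calculus, moving $\sup_z$ inside the time integral therefore costs a factor $\la D=R$. This proves the first statement.

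Next, \eqref{eq:trace} and the bound $|\partial u_\ka|\lesssim\ka^{-\veps}$ give
\[
\osc_{1/\mu,\rho}(\partial u_\ka|_0)\lesssim\min(1,\ka/\mu)\cdot\begin{cases}\rho^d\ka^{-\veps},&\ka\leq1/\rho,\\ R^{1/2}M_R\,\ka^{-d-\veps}\max(1,\ka/\la)^{d/2},&\ka>1/\rho.\end{cases}
\]
Use $\min(1,\ka/\mu)\leq(\ka/\mu)^d$ for $\ka\leq\la$. The sum over all $\ka$ is then $\lesssim R^{1/2}M_R\rho^\veps\mu^{-d}$. By Proposition \ref{prop:null} (2), $\partial^2\ph$ is tame. The statements about $G^\alpha$ and the derivatives of $G^{\alpha\beta}$ now follow from \eqref{eq:chain}.

Finally, let $X=(y,\ph(t,y))$ and $\mathbf n=\mathrm d(x_n-\ph)$. Since $\Sigma$ is null,
\[
G^{zz}=\big(g^{ij}_{\leq\la/8}(X+h+ze_n)-g^{ij}_{\leq\la/8}(X)\big)\mathbf n_i\mathbf n_j-\big(g^{ij}(u)-g^{ij}_{\leq\la/8}\big)(X)\,\mathbf n_i\mathbf n_j.
\]
The first difference is an integral of $\nabla g_{\leq\la/8}$ over the segments from $X$ to $X+h$ and from there to $X+h+ze_n$. After multiplication by $\la$ it is $O(R)$, and it is tame by \eqref{eq:chain} and \eqref{eq:slice}. For the second difference, use \eqref{eq:chain} and the estimate
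\[
\big\|\la(u-u_{\leq\la/8})|_0\big\|_{[0,t_0],\rho}\lesssim R^{1/2}\la^{-d-\veps}M_R,
\]
which follows from \eqref{eq:trace}.
\end{proof}

\subsubsection{Products}

A \emph{cutoff} is a function $\chi=\chi_0(Y,z/D)$, where $\chi_0(Y,Z)$ lies in a bounded subset of the Schwartz class, vanishes for $|Z|>2$, and has $Y$-spectrum in a fixed ball. At each time, set
\[
|F|_*:=(\rho^{2d}D)^{-1/2}R^{-d}\,\big\|\lb Y\rb^2\Pi_{\leq2\nu}F\big\|_{L^2_{y,z}}.
\]

\begin{lemma}\label{lem:product}
Let $\chi$ be a cutoff, let $f$ be a component of $\la^\sigma V_\ka(\cdot+h')$ with $\ka\eqsim\la$, and let $|b|\leq B\lb Y\rb$. Then
\begin{equation}\label{eq:prod0}
\int_I|\chi bf|_*\ud t\lesssim|I|Ba+\lb\la h'\rb R^{-1}[b]\,a_R\log\la.
\end{equation}
If $b$ is also Lipschitz in $y$, then for $j\in\{1,2\}$ and $t\in I$,
\begin{align}
\int_I|\chi b\nabla_y^jf|_*\ud t&\lesssim|I|(B\nu^j+\la^{j-1})a+\la^{j-1}\lb\la h'\rb R^{-1}[\nabla_yb]\,a_R\log\la,\label{eq:prodj}\\
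|\chi bf(t)|_*&\lesssim(B+R^{-d}\rho^{1/2})\|v[t]\|_{\X^{r,\infty}}\lesssim(B+R^{-1})a.\label{eq:prodfix}
\end{align}
\end{lemma}

\begin{proof}
Write $f=\Pi_{\leq C\nu}f+\sum_{\mu\gg\nu}\Pi_\mu f$, with $\mu$ increasing dyadically. The first part is estimated by Lemma \ref{lem:fixed} (1), and contributes $B\nu^ja$ at each time. Since $\chi$ has $y$-frequencies $\lesssim\nu$, the piece $\Pi_\mu f$ only interacts with the part $b_\mu$ of $b$ at frequencies $\eqsim\mu$. If $b$ is Lipschitz, then $|b_\mu|\lesssim1/\mu$. By Lemma \ref{lem:fixed} (3), the range $\mu\gg\la$ contributes $Ba$ at each time in \eqref{eq:prod0}, and $\la^{j-1}a$ in \eqref{eq:prodj}.

There remain $O(\log\la)$ values $\nu\ll\mu\lesssim\la$. By the decay of $\chi$, it suffices to work on one tube of radius $\rho$. As in the proof of \eqref{eq:slice}, \eqref{eq:level} gives
\[
\|\Pi_\mu f\|_{L^2_{t,z,y}}\lesssim\lb\la h'\rb D^{1/2}R^{-1/2}\rho^d(\rho\mu)^da_R
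\]
on such a tube, while $\|b_\mu\|_{L^2_tL^\infty_zL^2_y}\lesssim R^{-1/2}\mu^{-d}[b]$. This bounds the product in $L^1_tL^2_zL^1_y$. The operator $\Pi_{\leq2\nu}$ maps $L^1_y$ to $L^2_y$ with norm $\lesssim\nu^d$. So each $\mu$ contributes $\lesssim\lb\la h'\rb R^{-1}[b]a_R$, which proves \eqref{eq:prod0}. For \eqref{eq:prodj}, the derivatives cost $\mu^j$, and passing from $b_\mu$ to $\nabla_yb_\mu$ gains $\mu^{-1}$.

For \eqref{eq:prodfix}, use Lemma \ref{lem:fixed} (2) in place of \eqref{eq:level}, together with
\[
\sum_{\nu\ll\mu\lesssim\la}\mu^{-1}(\rho\mu)^{d+1/2}\lesssim\rho^{1/2}\lesssim R^{-1/2}.\qedhere
\]
\end{proof}

\subsubsection{Freezing the metric}

Fix $t_*\in I$. Let $G_0$ be the matrix of the untruncated and untranslated metric $g(u)$ in our coordinates, at the point of $\Sigma$ with $t=t_*$ and $y=\gamma(t_*)$. Along the generator $\gamma$, the metric dual of $\mathrm dz$ is a nonzero multiple of $L=\partial_t$. Hence
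\begin{equation}\label{eq:G0}
G_0^{tt}=-1,\qquad G_0^{zz}=G_0^{kz}=0,\qquad|G_0^{tz}|\eqsim1,\qquad(G_0^{kl})=(m^{kl})\gtrsim1.
\end{equation}
The $kz$-components of $g(u)$ vanish along the whole generator. So $E:=G_0-G$ satisfies
\begin{equation}\label{eq:E}
E^{tt}=0,\qquad|E|\lesssim R^{-1}\lb Y\rb,\qquad|E^{kz}|\lesssim\rho\lb Y\rb,\qquad|\la E^{zz}|\lesssim R.
\end{equation}

\begin{lemma}\label{lem:freeze}
Let $\chi$ be a cutoff and $w$ a component of $\la^\sigma V_\la$. Then
\[
G_0^{\alpha\beta}\partial_\alpha\partial_\beta(\chi w)=\Phi_0+\partial_t\Phi_1,
\]
where $\Phi_0$ and $\Phi_1$ vanish for $|z|>2D$, and
\[
\int_I|\Phi_0|_*\ud t\lesssim\la\big(R|I|a+\la^{-\veps/4}M_Ra_R\big),\qquad\sup_{t\in I}\big(R|\Phi_1|_*+|\partial(\chi w)|_*\big)\lesssim\la a.
\]
If $w=\la^{\sigma+1}v_\la$, then $\int\Phi_1\ud y\ud z=-2\sum_{\beta\neq t}\int\chi G^{t\beta}\partial_\beta w\ud y\ud z$.
\end{lemma}

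\begin{proof}
Let $\mathcal F=g^{ij}_{\leq\la/8}\partial_i\partial_jw$. Since $\partial_t\chi=0$, the identity holds with
\begin{align*}
\Phi_1&=2\sum_{\beta\neq t}\big(G_0^{t\beta}(\partial_\beta\chi)w+\chi E^{t\beta}\partial_\beta w\big),\\
\Phi_0&=2G_0^{kl}\partial_l\big((\partial_k\chi)w\big)-G_0^{kl}(\partial_k\partial_l\chi)w\\
&\quad+\chi\big(E^{zz}\partial_z^2w+2E^{kz}\partial_k\partial_zw+E^{kl}\partial_k\partial_lw\big)\\
&\quad+\chi\sum_{\beta\neq t}(2\partial_tG^{t\beta}-G^\beta)\partial_\beta w+\chi\mathcal F.
\end{align*}
Integration by parts gives the formula for $\int\Phi_1$.

Both $\la^{-1}\partial_zw$ and $\la^{-2}\partial_z^2w$ are superpositions of functions $f$ as in Lemma \ref{lem:product}, with weights that decay rapidly in $\la h'$. So is $\la^{-1}\partial_kw$, up to bounded Lipschitz factors. Hence \eqref{eq:prodfix} and \eqref{eq:E} give $|\Phi_1|_*\lesssim(D^{-1}+\rho^{-1})a\lesssim\la a/R$.

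The first line of $\Phi_0$ has norm $\lesssim(\nu/\rho+\la)a\lesssim\la Ra$ at each time. For the three terms in the second line, use respectively \eqref{eq:prod0} with $b=\la E^{zz}$ and $B\eqsim R$, \eqref{eq:prodj} with $j=1$ and $B\eqsim\rho$, and \eqref{eq:prodj} with $j=2$ and $B\eqsim1/R$. Note that $\rho\nu=R$ and $\nu^2/R=\la R$. For the sum in the third line, use \eqref{eq:prod0} with $B\eqsim1$. By Lemma \ref{lem:tame}, each of these terms obeys the required bound, as $\rho^\veps\log\la\lesssim\la^{-\veps/4}$.

It remains to treat $\mathcal F$. If $w=\la^{\sigma+1}v_\la$, then $\mathcal F=\la^{\sigma+1}(F^1+F^2+F^3)$. The term $F^1$ is covered by \eqref{eq:prod0} and Lemma \ref{lem:tame}. Since $\sigma>d$ and $d\leq1$,
\begin{equation}\label{eq:Fsup}
\la^\sigma|F_\la|\lesssim\la^da\leq\la a,\qquad\la^\sigma|F^3|\lesssim\la^{d-1}a\leq a,
\end{equation}
which deals with $F^3$. For $F^2$, Bernstein's inequality in $y$ shows that, if $|F|\leq\Omega_\la*F'$, then
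\[
|\chi F|_*\lesssim\rho^{-2d}\sup_z\|\lb Y\rb^2\chi F\|_{L^1_y}\lesssim\rho^{-2d}\la\int\lb Y\rb^{-10}\lb z/D\rb^{-10}F'\ud y\ud z.
\]
Apply the Cauchy--Schwarz inequality, and \eqref{eq:slab} for $\partial u_{\ka'}$ and for $V_\ka$. Since $\la D=R$, we get
\[
\int_I|\chi\la^\sigma F^2|_*\ud t\lesssim\sum_{\ka\gg\la}\la^\sigma\ka^{-d/2-\veps}\ka^{d/2-\sigma}M_Ra_R\lesssim\la^{-\veps}M_Ra_R.
\]

Now let $w=\la^\sigma\partial_jv_\la$, the derivative being taken in the original coordinates. Then $\mathcal F$ is the sum of $\la^\sigma\partial_jF_\la$ and of terms $\la^\sigma(\partial_jg_{\leq\la/8})\nabla\partial v_\la$. By \eqref{eq:chain}, the latter have the form already treated. So does $\la^\sigma\nabla F_\la$, because $F_\la$ has frequencies $\lesssim\la$. The original time derivative equals the new one plus $c\cdot\nabla$, with $c$ bounded and Lipschitz in $y$. So for $j=0$ the only new term is $\partial_t(\chi\la^\sigma F_\la)$. We move it into $\partial_t\Phi_1$, which is allowed since $R|\chi\la^\sigma F_\la|_*\lesssim R^{1-d}\la^da\lesssim\la a$.

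Finally, the bound for $\partial(\chi w)$ follows from \eqref{eq:prodfix}. Where $\partial_t^2v_\la$ occurs, we express it through $\nabla\partial v_\la$ and $F_\la$, and use \eqref{eq:Fsup}.
\end{proof}

\subsubsection{The induction}

We use two energy inequalities for the frozen operator. Let $t_1$ be the left endpoint of $I$, and let $W=\Pi_\nu(\chi w)$. Let $W_1$ solve $G_0^{\alpha\beta}\partial_\alpha\partial_\beta W_1=\Pi_\nu\Phi_1$ with zero data at $t_1$. By \eqref{eq:G0}, multiplication by $\partial_tW_1$ gives
\[
\tfrac12\partial_t\big(|\partial_tW_1|^2+G_0^{kl}\partial_kW_1\partial_lW_1\big)-G_0^{tz}\partial_z|\partial_tW_1|^2+\operatorname{div}_y(\cdots)=-\partial_tW_1\,\Pi_\nu\Phi_1,
\]
where we treat real and imaginary parts separately. Integrate over the side of $\{z=z_0\}$ on which the boundary term is nonnegative, and take the supremum over $z_0$. This yields
\[
\|\partial_tW_1\|_{L^\infty_zL^2_{t,y}}\lesssim\|\Pi_\nu\Phi_1\|_{L^1_zL^2_{t,y}}\lesssim\rho\sup_t\|\Pi_\nu\Phi_1\|_2.
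\]

The function $W_0=W-\partial_tW_1$ solves the frozen equation with source $\Pi_\nu\Phi_0$ and with data $(W,\partial_tW+\Pi_\nu\Phi_1)$ at $t_1$. The hyperplanes $\{z=z_0\}$ are null. So the usual energy flux through them controls the tangential derivatives of $W_0$, and
\[
\nu\|W_0\|_{L^\infty_zL^2_{t,y}}\lesssim\|\partial W(t_1)\|_2+\|\Pi_\nu\Phi_1(t_1)\|_2+\|\Pi_\nu\Phi_0\|_{L^1_tL^2}.
\]
Since $\rho/R=1/\nu$ and $D^{1/2}\la/\nu=R^{-1/2}$, Lemma \ref{lem:freeze} now gives
\[
\|\Pi_\nu(\chi w)\|_{L^\infty_zL^2_{t,y}}\lesssim\rho^dR^{d-1/2}\big(a+\la^{-\veps/4}M_Ra_R\big).
\]
The commutator $[\chi,\Pi_\nu]$ gains a factor $(\rho\nu)^{-1}=R^{-1}$, and it only involves frequencies $\lesssim\nu$ of $w$. By Lemma \ref{lem:fixed} (2), the same bound therefore holds for $\chi\Pi_\nu w$.

Choose $\chi$ with $|\chi_0(Y,0)|\geq1$ for $|Y|\leq1$. We have then estimated the term with $S=R$ and $\ka=\la$ in the definition of $K_R(v)$. The terms with $\ka\lesssim1$ or $S\gg\sqrt\ka$ are $O(a)$, by Lemma \ref{lem:fixed} (3). Apply this with each $S\geq R$ in place of $R$, and recall that $\la\gtrsim S^2$. We obtain
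\begin{equation}\label{eq:recursion}
K_R(v)\lesssim a+R^{-\veps/2}\big(1+K_{2R}(u'')\big)\big(a+K_{2R}(v)\big).
\end{equation}

Smoothness gives $K_R(v)\lesssim R^{-d}\sup_{t,\ka}\ka^\sigma\|V_\ka\|_\infty\to0$ as $R\to\infty$. For $v=u''$, \eqref{eq:recursion} reads $K_R\leq C(1+R^{-\veps/2}(1+K_{2R})^2)$. Choose $R_0$ with $R_0^{-\veps/2}(1+2C)^2\leq1$. Downward induction gives $K_R(u'')\leq2C$ for all $R\geq R_0$. For general $v$, \eqref{eq:recursion} then gives $K_R(v)\leq C'a+\frac12K_{2R}(v)$ for $R\geq R_0$, after increasing $R_0$. Hence $K_{R_0}(v)\lesssim a$. The levels $S\leq R_0$ are covered by Lemma \ref{lem:fixed} (2). This proves Proposition \ref{prop:flux}.\qed

\subsection{Proof of Theorem \ref{thm:linear}}

Fix $t_0\in(0,T]$, $\la\gg1$ and a sign, and let $\Sigma$ be as in Proposition \ref{prop:null}. We apply Lemma \ref{lem:freeze} with
\[
R=1,\quad I=[0,t_0],\quad t_*=t_0,\quad h=0,\quad\gamma(t_0)=0,\quad w=\la^{\sigma+1}v_\la.
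\]
By Proposition \ref{prop:flux}, $M_1a_1\lesssim a$. If $F$ vanishes for $|z|>2D$, then $\la^{d+1}|\int F\ud y\ud z|\lesssim|F|_*$. So integrating the frozen equation in $(y,z)$ shows that
\[
J(t):=\la^{d}\int\chi\Big(\partial_tw-2\sum_{\beta\neq t}G^{t\beta}\partial_\beta w\Big)\ud y\ud z
\]
satisfies $|J(t_0)-J(0)|\lesssim(T+\la^{-\veps/4})a$. By \eqref{eq:prodfix}, $|J(0)|\lesssim\|v[0]\|_{\X^{r,\infty}}$.

At time $t_0$ we return to the original derivatives. By \eqref{eq:prodfix} with $B\eqsim\rho$, the Lipschitz coefficients can be frozen at the origin at a cost of $O(\rho^{1/2}a)$. As $\nabla\ph(t_0,0)=0$, this leaves
\[
\la^{d+1+\sigma}\int\chi\,\big(\partial_tv_\la-c_\pm\partial_nv_\la+c^k\partial_kv_\la\big)(t_0,y,\ph(t_0,y)+z)\ud y\ud z,
\]
with bounded constants $c^k$, and with $c_\pm=H_\pm+2g^{0n}$ evaluated at the origin.

Next we remove $\ph$. Replace it by $\tau\ph$ and differentiate in $\tau\in[0,1]$. The result is the pairing of a $\la$-wave of size $a$, in the coordinates given by $\tau\ph$, with $\la^{d+1}\chi\la\ph$. By Proposition \ref{prop:null} (1), $|\nabla_Y^j(\chi\la\ph)|\lesssim\rho^\veps\lb Y\rb^{-N}$ for $j\leq2$. Hence Lemma \ref{lem:fixed} (2) bounds the pairing by a multiple of $\rho^\veps a\sum_SS^{-2}S^{d+1/2}\lesssim\rho^\veps a$, where the sum is over dyadic $S\geq1$. Once $\ph$ is removed, integration by parts shows that the terms with $c^k$ are $O(\rho a)$.

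Since $|c_+-c_-|\gtrsim1$, combining the two signs gives
\begin{equation}\label{eq:packet}
\la^{d+1+\sigma}\Big|\int\chi_0(\sqrt\la\,y,\la x_n)f(x)\ud x\Big|\lesssim\|v[0]\|_{\X^{r,\infty}}+(T+\la^{-\veps/4})a
\end{equation}
for $f=\partial_tv_\la(t_0)$ and for $f=\partial_nv_\la(t_0)$. The same holds after any rigid motion.

Rotate $\w\in\Theta_\la$ to $e_n$. Then $P_\la^\w\partial_tv$ and $\la P_\la^\w v$ are obtained from $\partial_tv_\la$ and $\partial_nv_\la$, respectively, by convolution with a kernel $\la^{d+1}k(\sqrt\la\,y,\la x_n)$. Here $k$ lies in a bounded subset of the Schwartz class and has spectrum in a fixed ball. A partition of unity in the last variable writes $k$ as a rapidly convergent sum of translates of functions $\chi_0$. Therefore $\la^\sigma\|P^\w_\la(\la v,\partial_tv)(t_0)\|_\infty$ is bounded by the right-hand side of \eqref{eq:packet}.

We use this for $\la\geq\la_0$, and integrate \eqref{eq:crude} in time for $\la<\la_0$. Altogether,
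\[
a\leq C\|v[0]\|_{\X^{r,\infty}}+\big(C\la_0^{-\veps/4}+C(\la_0)T\big)a.
\]
Choosing first $\la_0$ large and then $T_0$ small completes the proof.\qed

\section{Well-posedness}\label{sec:wp}

We now pass from the linear estimate to the nonlinear problem.

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
Let $n\in\{2,3\}$, $p\in[2,\infty]$, $s>\frac{n+3}4+\frac{n+1}{2p}$ and $M_0>0$. Then there exist $T,C,\veps>0$ such that the following holds. For all real data with $\|u[0]\|_{\X^{s,p}}\leq M_0$, the system \eqref{eq:main} has a solution $u\in C^{1,\veps}([0,T]\times\Rn)$ with
\begin{equation}\label{eq:persist}
\sup_{0\leq t\leq T}\|u[t]\|_{\X^{s,p}}\leq C\|u[0]\|_{\X^{s,p}}.
\end{equation}
If $s>\frac32$, then $u$ is the only $C^1$ solution with these data for which $u[t]$ is bounded in $\X^{s,p}$. In this case, two solutions with data of norm at most $M_0$ satisfy
\[
\sup_{0\leq t\leq T}\big\|\lb x\rb^{-2}(u-\wt u)[t]\big\|_{H^{1/2}\times H^{-1/2}}\leq C\big\|\lb x\rb^{-2}(u-\wt u)[0]\big\|_{H^{1/2}\times H^{-1/2}}.
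\]
\end{theorem}

\begin{proof}
Choose $\veps\in(0,\frac14]$ with $s\geq s_*(p)+2\veps$. First let the data be Schwartz functions with compact spectrum. By the classical theory \cite{HKM}, there is a smooth solution $u$, and it can be continued as long as its Sobolev norms remain bounded. By Proposition \ref{prop:para} (1), this is the case as long as $\partial u$ is bounded.

Split the data according to Lemma \ref{lem:split}, with $2\veps$ in place of $\veps$. The two parts have total norm at most some $M_1\lesssim M_0$. Let $u'$ and $u''$ be their evolutions under $\La$, so that $u=u'+u''$. Let $\mathcal E(t)$ be the left-hand side of \eqref{eq:hyp}. It is continuous in $t$, and $\mathcal E(0)\leq M_1$.

Suppose that $\mathcal E\leq M:=M_1+1$ on $[0,T]$. If $T$ is small, Proposition \ref{prop:para} and Theorem \ref{thm:linear} bound $u'[t]$ in $\X^{s_*(2)+2\veps,2}$ and $u''[t]$ in $\X^{s_*(\infty)+2\veps,\infty}$, in terms of $M$. Use these bounds for frequencies above $\Lambda$, and \eqref{eq:crude} for those below $\Lambda$. This gives
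\[
\mathcal E(t)\leq M_1+C(M)\big(\Lambda^{-\veps}+T\Lambda^{2}\big)\leq M_1+\tfrac12
\]
for $\Lambda$ large and then $T$ small. By continuity, $u$ exists and satisfies \eqref{eq:hyp} up to a time $T$ that depends on the data only through $M_0$.

Since $s>s_*(\infty)>1$, the solution operator of $\La$ is bounded on both $\X^{s,2}$ and $\X^{s,\infty}$ for $H^\infty$ data, after decreasing $T$. The maps $f\mapsto(P_\la^\w f)$ and $(f_{\la,\w})\mapsto\sum\wt P_\la^\w f_{\la,\w}$ exhibit $\B^{s,p}$ as a retract of a weighted $\ell^p(L^p)$ space. The second map sends finite families of simple functions into $H^\infty$, and $r_p$ is affine in $1/p$. So the weighted Riesz--Thorin theorem gives boundedness on $\X^{s,p}$. As $\La u=0$, this is \eqref{eq:persist}.

For general data, fix a Schwartz function $\theta$ with $0\leq\theta\leq1=\theta(0)$ and with spectrum in a small ball. The data $\theta(x/m)(u[0])_{\leq m}$, $m\in\mathbb N$, are as above. Their norms are $\lesssim\|u[0]\|_{\X^{s,p}}$, because multiplication by $\theta(x/m)$ only couples neighboring pairs $(\la,\w)$. By Lemma \ref{lem:split} and \eqref{eq:crude}, the corresponding solutions are bounded in $C^{1,\veps}([0,T]\times\Rn)$. A subsequence converges in $C^1_{\mathrm{loc}}$ to a solution, and \eqref{eq:persist} follows from Fatou's lemma.

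Finally, let $s>\frac32$. Write \eqref{eq:main} as $\partial_t^2u=\operatorname{div}(G(u)\partial u)+\wt q(u)(\partial u,\partial u)$, and subtract the equations for two solutions. Then $w=u-\wt u$ solves an equation as in Lemma \ref{lem:stab}. Its coefficients are sums of products of $\partial u$, $\partial\wt u$ and bounded Lipschitz functions. These are multipliers of $H^{1/2}$, by Lemma \ref{lem:mult}. So Lemma \ref{lem:stab} gives the remaining statements.
\end{proof}

\subsection{Corollaries}

Theorem \ref{thm:main} and \eqref{eq:embed} extend the linear fixed-time estimates to \eqref{eq:main}, with the same loss of derivatives.

\begin{corollary}\label{cor:classical}
Let $n\in\{2,3\}$, $p\in[2,\infty]$ and $r>\frac{n+1}2+\frac1p$. For all data in $B^r_{p,p}\times B^{r-1}_{p,p}$, the system \eqref{eq:main} has a local $C^1$ solution with
\[
\sup_t\|u[t]\|_{B^{r'}_{p,p}\times B^{r'-1}_{p,p}}\lesssim\|u[0]\|_{B^r_{p,p}\times B^{r-1}_{p,p}},\qquad r'=r-(n-1)\big(\tfrac12-\tfrac1p\big).
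\]
The time of existence and the constant are uniform on bounded sets of data. If $r-r_p>\frac32$, the solution is unique in the class of Theorem \ref{thm:main} with $s=r-r_p$.
\end{corollary}

For $n=2$, this gives existence for data in $C^{3/2+\veps}\times C^{1/2+\veps}$, and existence and uniqueness for data in $W^{5/3+\veps,6}\times W^{2/3+\veps,6}$. Both exponents lie below the Sobolev threshold $\frac74$.

\begin{corollary}\label{cor:Einstein}
Let $s>\frac32$. Let $\mathbf h\in\B^{s,\infty}$ be a uniformly positive definite metric on $\R^3$, let $\mathbf k\in\B^{s-1,\infty}$ be a symmetric tensor, and suppose that the vacuum constraint equations hold in distributions. Then, for some $T,\veps>0$, there is a $C^{1,\veps}$ Lorentzian metric $\mathbf g$ on $[0,T]\times\R^3$ with $\operatorname{Ric}(\mathbf g)=0$ in distributions, such that $\{t=0\}$ has first and second fundamental forms $\mathbf h$ and $\mathbf k$.
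\end{corollary}

\begin{proof}
We follow the reduction of \cite{CB}. We may assume that $s=\frac32+\delta$ with $0<\delta<\frac12$. Set $\Gamma^m=\mathbf g^{ij}\Gamma^m_{ij}$. The reduced equations $\operatorname{Ric}_{ij}=\nabla_{(i}\Gamma_{j)}$ take the form \eqref{eq:main} for the difference of $\mathbf g$ and the Minkowski metric, after dividing by $-\mathbf g^{00}$ and modifying the coefficients outside a compact set of metrics.

At $t=0$ take lapse one and shift zero, and choose $\partial_t\mathbf g_{0j}$ so that $\Gamma=0$. Then $\partial_t\mathbf g(0)$ is a sum of products $FA$, with $F\in C^{1,\delta}$ and $A\in\B^{s-1,\infty}\subseteq C^\delta$. Such a product lies in $\B^{s-1,\infty}$. Indeed, Taylor's formula gives $P_\la(FA)=FA_\la+O(\la^{-1-\delta})$, and $A_\la$ is a $\la$-wave of size $\la^{-1-\delta}$. The proof of \eqref{eq:prodfix}, with $\ph=0$ and $R=1$, shows that the wave packet coefficients of $FA_\la$ are $O(\la^{-1-\delta})$ as well.

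Let $\mathbf g$ be given by Theorem \ref{thm:main}, and consider the smooth approximations in its proof. For these, the Bianchi identity gives $\nabla^i\nabla_i\Gamma_j+\operatorname{Ric}_j{}^i\,\Gamma_i=0$. After $\partial_t^2\mathbf g$ is eliminated by the reduced equations, this is an equation as in Lemma \ref{lem:stab}, with uniform bounds. At $t=0$, the reduced equations express $\partial_t\Gamma$ linearly in the constraint quantities, in $\Gamma$ and in the spatial derivatives of $\Gamma$. Thus $\Gamma(0)$ has the form $F(\mathbf g)\partial\mathbf g$, while $\partial_t\Gamma(0)$ is a sum of spatial derivatives of such terms and of terms $F(\mathbf g)\partial\mathbf g\,\partial\mathbf g$. Both expressions vanish for the limiting data.

At $t=0$, the approximations of $\lb x\rb^{-2}F(\mathbf g)\partial\mathbf g$ converge in $L^2$ and are bounded in $H^{(1+\delta)/2}$. Hence $\lb x\rb^{-2}\Gamma[0]\to0$ in $H^{1/2}\times H^{-1/2}$. By Lemma \ref{lem:stab}, the limit satisfies $\Gamma=0$, and so $\operatorname{Ric}(\mathbf g)=0$.
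\end{proof}

\begin{remark}
There are such data whose curvature is not locally square integrable. Let $\frac32<s<2$. Let $\tau\in\B^{s-1,\infty}\setminus H^1$ be a small, compactly supported, trace-free and divergence-free tensor, such as the linearized Cotton--York tensor of a suitable sum of the kind following \eqref{eq:embed}. The Lichnerowicz equation $8\Delta\phi=-|\tau|^2\phi^{-7}$ has a solution close to $1$ in $C^{s+1/2}\subseteq\B^{s,\infty}$, by contraction. Then $\mathbf h_{ij}=\phi^4\delta_{ij}$ and $\mathbf k=\phi^{-2}\tau$ satisfy the hypotheses. Since $\mathbf k\notin H^1_{\mathrm{loc}}$, the Codazzi equation shows that the curvature on the initial slice is not in $L^2_{\mathrm{loc}}$.
\end{remark}

\section{Sharpness}\label{sec:sharp}

In this section we show that $s_*(p)$ cannot be lowered when $p>2$. The example is the flat wave equation in a different system of wave coordinates. A change of coordinates that is small in norm can bend a wave front sharply, and for $p>2$ the norm detects the bending.

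\begin{theorem}\label{thm:sharp}
Let $n\in\{2,3\}$. There is a system \eqref{eq:main}, with $q=0$, that has the following property. For all $p\in(2,\infty]$ and $1\leq s<s_*(p)$, there are times $t_m\downarrow0$ and smooth solutions $u^{(m)}$ on $[0,t_m]\times\Rn$ such that
\[
\|u^{(m)}[0]\|_{\X^{s,p}}\to0\quad\text{and}\quad\|u^{(m)}[t_m]\|_{\X^{s,p}}\to\infty.
\]
\end{theorem}

\begin{proof}
Let $\zeta$ and $w$ solve the flat wave equation in coordinates $(t,X)$, with $\zeta$ real and $|\partial\zeta|\leq\frac12$. Set $x=X+\zeta(t,X)e_n$, and regard $U=\partial_{t,X}\zeta$ and $w$ as functions of $(t,x)$. The new coordinates solve the wave equation. So the flat wave operator becomes $g^{ij}(U)\partial_i\partial_j$, where
\[
g^{ij}(U)\xi_i\xi_j=-(\xi_0+U_0\xi_n)^2+\sum_{j=1}^n(\xi_j+U_j\xi_n)^2.
\]
After modifying $g$ for $|U|>\frac12$, we see that $u=(U,\operatorname{Re}w,\operatorname{Im}w)$ solves a fixed system \eqref{eq:main} with $q=0$.

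We choose parameters $1\ll A\ll\mu\ll\la$, in this order. Let $Z$ be the flat wave with $Z(1)=0$ and with $\partial_tZ(1)\in C_c^\infty$ equal to $-X_1^2$ for $|X|\leq10$. Then $Z(0,X)=X_1^2+\frac13$ for $|X|\leq9$. Set $\zeta=A\mu^{-2}Z(\mu t,\mu X)$. Then $U[0]=(A\mu^{-1}b_0(\mu x),Ab_1(\mu x))$, with $b_0,b_1$ in a bounded subset of $C^\infty_c$. For such $b$,
\[
\|P_\ka^\w(b(\mu\cdot))\|_p\lesssim\mu^{-n}\ka^{\frac{n+1}2(1-\frac1p)}\lb\ka/\mu\rb^{-N}.
\]
It follows that $\|U[0]\|_{\X^{s,p}}\lesssim A\mu^{s-s_*(p)}$, which tends to zero as $\mu\to\infty$.

Fix $0\neq\theta\in C_c^\infty$ supported in the unit ball. At time $1/\mu$, when $x=X$, prescribe $w=\theta(\mu x)e^{i\la x_n}$ and $\partial_tw=-i\la w$. Up to rapidly decaying tails, this function occupies boundedly many sectors. So, for large $\la$,
\begin{equation}\label{eq:lower}
\|w(1/\mu)\|_{\B^{s,p}}\gtrsim\la^{s+r_p}\mu^{-n/p}.
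\end{equation}

By the Fourier representation of $w$ and finite speed of propagation, $w$ and $\la^{-1}\partial_{t,X}w$ have the form $b(\mu X)e^{i\la X_n}$ at time $0$. Here $b$ ranges over a bounded subset of $C_c^\infty$ and is supported in $\{|X|\leq2\}$. Hence, in the coordinates $(t,x)$, both $w(0)$ and $\la^{-1}\partial_tw(0)$ have the form
\[
f(x)=b(\mu x)e^{i\la(x_n-Ax_1^2)},
\]
with $b$ again in a bounded subset of $C^\infty_c$. By nonstationary phase, only frequencies $\ka\eqsim\la$ matter as $\la\to\infty$. For these, $\sum_\w\|P_\ka^\w f\|_2^2\lesssim\mu^{-n}$.

The Fourier transform of $e^{i\la(x_n-Ax_1^2)}$ is a measure on the line $\la e_n+\R e_1$, with density of modulus $\eqsim(\la A)^{-1/2}$. Any translate of this line by at most $\la/2$ meets a sector in a segment of length $\lesssim\sqrt\la$. The Fourier transform of $b(\mu\cdot)$ is bounded in $L^1$, and is negligible for $|\xi|>\la/2$. Therefore $\|P^\w_\ka f\|_\infty\lesssim A^{-1/2}$ for large $\la$. By H\"older's inequality,
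\[
\|w[0]\|_{\X^{s,p}}\lesssim\la^{s+r_p}\mu^{-n/p}A^{-(\frac12-\frac1p)}.
\]
Multiply $w$ by $\la^{-s-r_p}\mu^{n/p}A^{\frac12(\frac12-\frac1p)}$, compare with \eqref{eq:lower}, and let $A\to\infty$.
\end{proof}

\appendix

\section{Energy estimates in $H^{1/2}$}

This appendix contains the two lemmas used for uniqueness and for the propagation of the gauge condition.

\begin{lemma}\label{lem:mult}
Let $p\in[2,\infty]$ and $s>\max(s_*(p),\frac32)$. Then each $A\in\B^{s-1,p}$ is a multiplier of $H^{1/2}$ and of $H^{-1/2}$, with norm $\lesssim\|A\|_{\B^{s-1,p}}$.
\end{lemma}

\begin{proof}
Let $A$ have norm one. We claim that there is a $\delta>0$ such that
\begin{equation}\label{eq:Morrey}
\Big(\fint_B|A_\la|^2\Big)^{1/2}\lesssim\la^{-\delta}(r\la)^{-1/2}
\end{equation}
for all balls $B$ of radius $r$ with $1/\la\lesssim r\leq1$.

If $r\geq\la^{-1/2}$, then the $P_\la^\w A$ are almost orthogonal on $B$. H\"older's inequality then bounds the left-hand side by a multiple of $r^{-n/p}\la^{1-s}$. It suffices to compare this with \eqref{eq:Morrey} at $r=1$ and at $r=\la^{-1/2}$. There we need $s>\frac32$ and $s>\frac54+\frac n{2p}$, and both hold.

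If $r\leq\la^{-1/2}$, split $A$ by Lemma \ref{lem:split}, and let $\veps=s-s_*(p)$. The part in $H^{n/2+\veps}$ contributes $\la^{-\veps}(r\la)^{-n/2}$. For the other part, group the sectors into $O((r\la)^{2d})$ caps of angular size $(r\la)^{-1}$. The caps are almost orthogonal on $B$, and each contains $O((r^2\la)^{-d})$ sectors of amplitude $\lesssim\la^{-d-\veps}$. This gives $\la^{-\veps}(r\la)^{-d}$, and proves the claim.

For $\ka\lesssim\la$, \eqref{eq:Morrey} and Bernstein's inequality on balls of radius $1/\ka$ give
\[
\|A_\la f_\ka\|_{H^{1/2}}\lesssim\la^{1/2}\|A_\la f_\ka\|_2\lesssim\la^{-\delta}\ka^{1/2}\|f_\ka\|_2.
\]
The sum of these terms is $\lesssim\|f\|_{H^{1/2}}$. The remaining paraproduct is bounded because $A\in L^\infty$. Duality gives the statement for $H^{-1/2}$.
\end{proof}

\begin{lemma}\label{lem:stab}
Let $u\in C^1([0,T]\times\Rn)$, with $\partial u(t)$ bounded in $C^\veps$. Let $w\in C^1$, with $w$ and $\partial w$ bounded, satisfy
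\[
g^{ij}(u)\partial_i\partial_jw=A^j\partial_jw+\operatorname{div}(A'w)+A''w.
\]
Suppose that $A^j(t)$, $A'(t)$ and $A''(t)$ are uniformly bounded as multipliers of $H^{1/2}$. Then
\[
\sup_t\|\lb x\rb^{-2}w[t]\|_{H^{1/2}\times H^{-1/2}}\lesssim\|\lb x\rb^{-2}w[0]\|_{H^{1/2}\times H^{-1/2}}.
\]
\end{lemma}

\begin{proof}
The function $\lb x\rb^{-2}w$ solves an equation of the same form. So we may drop the weight and assume that $w[t]$ is bounded in $H^1\times L^2$. With $G$ as in the proof of Proposition \ref{prop:para}, the left-hand side is $-\partial_t^2w+G(u)\nabla\partial w$. In both of our applications $\partial u$ is a multiplier of $H^{1/2}$, and we include this in the hypotheses. The equation then takes the form
\[
-\partial_t^2w+\operatorname{div}(G(u)\partial w)=F,\qquad\|F\|_{H^{-1/2}}\lesssim\|w[t]\|_{H^{1/2}\times H^{-1/2}}.
\]
Let $\Lambda=\lb D\rb^{-1/2}$. Since $G(u)\in C^{1,\veps}$, a paraproduct decomposition shows that $[\Lambda^{-1},G(u)]$ maps $L^2$ to $H^{1/2}$. Hence $[G(u),\Lambda]=\Lambda[\Lambda^{-1},G(u)]\Lambda$ maps $H^{-1/2}$ to $H^1$. So $\Lambda w$ solves the same equation with a source whose $L^2$ norm is $\lesssim\|\Lambda w[t]\|_{H^1\times L^2}$. The energy inequality for Lipschitz coefficients and Gronwall's lemma complete the proof.
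\end{proof}

\begin{thebibliography}{99}

\bibitem{AIT} A. Ai, M. Ifrim and D. Tataru, \emph{The time-like minimal surface equation in Minkowski space: low regularity solutions}, Invent. Math. \textbf{235} (2024).

\bibitem{BC} H. Bahouri and J.-Y. Chemin, \emph{\'Equations d'ondes quasilin\'eaires et estimations de Strichartz}, Amer. J. Math. \textbf{121} (1999).

\bibitem{Bony} J.-M. Bony, \emph{Calcul symbolique et propagation des singularit\'es pour les \'equations aux d\'eriv\'ees partielles non lin\'eaires}, Ann. Sci. \'Ecole Norm. Sup. \textbf{14} (1981).

\bibitem{EL} B. Ettinger and H. Lindblad, \emph{A sharp counterexample to local existence of low regularity solutions to Einstein equations in wave coordinates}, Ann. of Math. \textbf{185} (2017).

\bibitem{CB} Y. Four\`es-Bruhat, \emph{Th\'eor\`eme d'existence pour certains syst\`emes d'\'equations aux d\'eriv\'ees partielles non lin\'eaires}, Acta Math. \textbf{88} (1952).

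\bibitem{FP} D. Frey and P. Portal, \emph{$L^p$ estimates for wave equations with specific $C^{0,1}$ coefficients}, arXiv:2010.08326.

\bibitem{Grunrock} A. Gr\"unrock, \emph{On the wave equation with quadratic nonlinearities in three space dimensions}, J. Hyperbolic Differ. Equ. \textbf{8} (2011).

\bibitem{HPR} A. Hassell, P. Portal and J. Rozendaal, \emph{Off-singularity bounds and Hardy spaces for Fourier integral operators}, Trans. Amer. Math. Soc. \textbf{373} (2020).

\bibitem{HR} A. Hassell and J. Rozendaal, \emph{$L^p$ and $\mathcal H^p_{FIO}$ regularity for wave equations with rough coefficients}, arXiv:2010.13761.

\bibitem{HKM} T. Hughes, T. Kato and J. Marsden, \emph{Well-posed quasi-linear second-order hyperbolic systems with applications to nonlinear elastodynamics and general relativity}, Arch. Rational Mech. Anal. \textbf{63} (1977).

\bibitem{IT} M. Ifrim and D. Tataru, \emph{Testing by wave packets and modified scattering in nonlinear dispersive pde's}, arXiv:2204.13285.

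\bibitem{KR} S. Klainerman and I. Rodnianski, \emph{Improved local well-posedness for quasilinear wave equations in dimension three}, Duke Math. J. \textbf{117} (2003).

\bibitem{KRS} S. Klainerman, I. Rodnianski and J. Szeftel, \emph{The bounded $L^2$ curvature conjecture}, Invent. Math. \textbf{202} (2015).

\bibitem{Krylov} N. V. Krylov, \emph{Lectures on elliptic and parabolic equations in H\"older spaces}, Amer. Math. Soc., 1996.

\bibitem{Lindblad} H. Lindblad, \emph{Counterexamples to local existence for quasilinear wave equations}, Math. Res. Lett. \textbf{5} (1998).

\bibitem{LRS} N. Liu, J. Rozendaal and L. Song, \emph{$\mathcal H^1$ and $\mathrm{bmo}$ regularity for wave equations with rough coefficients}, arXiv:2502.02511.

\bibitem{LRSY} N. Liu, J. Rozendaal, L. Song and L. Yan, \emph{Local smoothing and Hardy spaces for Fourier integral operators on manifolds}, arXiv:2211.10521.

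\bibitem{Meyer} Y. Meyer, \emph{Remarques sur un th\'eor\`eme de J.-M. Bony}, Rend. Circ. Mat. Palermo (2), suppl. 1 (1981).

\bibitem{Miyachi} A. Miyachi, \emph{On some estimates for the wave equation in $L^p$ and $H^p$}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. \textbf{27} (1980).

\bibitem{Ohlmann} G. Ohlmann, \emph{Ill-posedness of a quasilinear wave equation in two dimensions for data in $H^{7/4}$}, Pure Appl. Anal. \textbf{5} (2023).

\bibitem{Peral} J. Peral, \emph{$L^p$ estimates for the wave equation}, J. Funct. Anal. \textbf{36} (1980).

\bibitem{Rozendaal} J. Rozendaal, \emph{Local smoothing and Hardy spaces for Fourier integral operators}, arXiv:2106.05101.

\bibitem{RS} J. Rozendaal and R. Schippa, \emph{Nonlinear wave equations with slowly decaying initial data}, arXiv:2203.06412.

\bibitem{SSS} A. Seeger, C. D. Sogge and E. M. Stein, \emph{Regularity properties of Fourier integral operators}, Ann. of Math. \textbf{134} (1991).

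\bibitem{Smith} H. F. Smith, \emph{A Hardy space for Fourier integral operators}, J. Geom. Anal. \textbf{8} (1998).

\bibitem{ST} H. F. Smith and D. Tataru, \emph{Sharp local well-posedness results for the nonlinear wave equation}, Ann. of Math. \textbf{162} (2005).

\bibitem{Stein} E. M. Stein, \emph{Harmonic analysis: real-variable methods, orthogonality, and oscillatory integrals}, Princeton Univ. Press, 1993.

\bibitem{Tataru} D. Tataru, \emph{Strichartz estimates for second order hyperbolic operators with nonsmooth coefficients III}, J. Amer. Math. Soc. \textbf{15} (2002).

\bibitem{Wang} C. Wang, \emph{Sharp local well-posedness for quasilinear wave equations with spherical symmetry}, arXiv:2003.13592.

\end{thebibliography}

\end{document}
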